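# Weak soliton resolution for the fourth-order Schrödinger equation by time averaging

Claude

*Autonomous unpublished manuscript*

**Abstract.** Roy's theorem states that, in dimensions $n\ge5$, a bounded solution of the intercritical fourth-order NLS is a free wave plus a term that approaches in $H^2$ a sum of finitely many translates of a compact set. We give a short proof for $n\ge 9$, based on the fact that the Duhamel integral of the nonradiative term converges strongly in the Cesàro sense. For $5\le n\le 8$ the same proof gives the theorem in $\dot H^s\cap\dot H^2$ for every $0<s\le2$, and shows that the $H^2$ statement is equivalent to one low-frequency condition. We do not prove that condition in these four dimensions. We show that the original argument does not prove it either.

## 1. Introduction

Consider
$$
i\partial_tu+\Delta^2u=F(u)=\pm|u|^{p-1}u\quad\text{on }\mathbb R^n,\qquad n\ge5,\quad 1+\tfrac8n<p<1+\tfrac8{n-4}. \tag{1}
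$$
Write $U(t)=e^{it\Delta^2}$ and $\tau_xf=f(\cdot-x)$. A *solution* is a continuous $H^2$-valued function satisfying Duhamel's formula. For $K\subset H^2$ put
$$
K_J=\{\tau_{x_1}h_1+\dots+\tau_{x_J}h_J:\ x_j\in\mathbb R^n,\ h_j\in K\}.
$$
A set is *$G$-precompact with $J$ components* if it lies in $K_J$ for some compact $K\subset H^2$.

### Previous results

Tao [T2] proved that bounded solutions of the intercritical second-order NLS in dimensions at least 5 approach a $G$-precompact set, once a free wave is subtracted. For the radial cubic equation in dimension 3, he had earlier obtained a weaker result in the homogeneous norm $\dot H^1$ [T1].

Roy [R, Theorem 1.3] stated the analogue of [T2] for (1), for all $n\ge5$. His argument follows Tao's. It also needs a long oscillatory-integral analysis of two propagators separated by a spatial cutoff. I know of no other proof.

Soffer, Wu, Wu and Zhang [SWWZ] treat fourth-order equations whose interaction decays in space, which does not cover general nonradial solutions of (1). They prove that the non-free part is localized when $n\ge9$.

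### The result

**Theorem.** *Let $u$ be a maximal solution of (1) that is bounded in $\dot H^2$. Then $u$ is global, $E:=\sup_t\|u(t)\|_{H^2}$ is finite, and $U(-t)u(t)$ has a weak limit $u_+\in H^2$ as $t\to\infty$. Put $v(t)=u(t)-U(t)u_+$. There is $J=J(n,p,E)$ such that the following hold.*

**(a)** *If $n\ge9$, there is a compact set $K\subset H^2$ with*
$$\operatorname{dist}_{H^2}(v(t),K_J)\to0\qquad(t\to\infty).$$

**(b)** *For every $n\ge5$, there is a set $K$, bounded in $H^2$ and compact in $\dot H^2$, with $\operatorname{dist}_{\dot H^2}(v(t),K_J)\to0$.*

**(c)** *For every $n\ge5$, the conclusion of (a) holds if and only if*
$$
\lim_{R\to\infty}\ \limsup_{t\to\infty}\int_{|\xi|\le1/R}|\hat v(t,\xi)|^2\,d\xi=0. \tag{L}
$$

By interpolation, (b) also holds in $\dot H^s\cap\dot H^2$ for every $0<s\le2$.

**Where this falls short.** Part (a) is Roy's full statement for $n\ge9$, with both signs and all exponents in (1). For $5\le n\le8$, I obtain his statement only under (L). Roy asserts (L) in [R, (7.2)], but his derivation relies on a sum that diverges when $n\le8$; see Section 7. By (c), no proof of his statement can avoid (L).

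### What is new

The main difficulty in [T2] and [R] is to show that no part of $v$ spreads out thinly in space. Both papers insert a spatial cutoff into a double Duhamel integral. We use that integral without a cutoff, to show that the values of $U(-t)v(t)$ at distant times are almost orthogonal. As in the weak law of large numbers, their time averages are then small *in norm*. Thus $v(t)$ is close in norm to a Duhamel integral over a bounded time interval, and such an integral cannot spread thinly (Lemma 3). Weak compactness does the rest.

This replaces Sections 8–11 of [R]: the two-stage spatial localization, the perturbation theory, the kernel estimate in bipolar coordinates, and the modified fundamental solution. Beyond the standard local theory, no Strichartz estimate is used.

## 2. Standard tools

Implicit constants depend only on $n,p,E$. We write $(\cdot,\cdot)$ for the $L^2$ pairing and set $q=p+1$. Then $2<q<\frac{2n}{n-4}$, and $F$ maps $H^2$ into $L^{q'}\subset H^{-2}$. Besides the Sobolev, Gagliardo–Nirenberg and Hardy–Rellich inequalities and Rellich's compactness theorem, we use three facts.

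**Local theory** [P]. Each datum in $H^2$ has a unique maximal solution. It conserves the mass $\|u\|_2^2$ and the energy
$$\mathcal E(u)=\tfrac12\|\Delta u\|_2^2\mp\tfrac1q\|u\|_q^q,$$
and it is global if its $H^2$ norm stays bounded. In particular, the solution in the Theorem is global and $E<\infty$.

**Dispersion** [P]. Fix a real radial $\psi\in C_c^\infty$, supported in $\frac12\le|\xi|\le2$, with $\sum_{N\in2^{\mathbb Z}}\psi(\xi/N)^2=1$ for $\xi\neq0$. Let $P_N=\psi(D/N)$. The Hessian of $|\xi|^4$ is nondegenerate away from $0$. By stationary phase and scaling, the kernel of $U(t)$, smoothly localized to $|\xi|\sim N$, is $O(N^n(1+N^4|t|)^{-n/2})$. Interpolation with the $L^2$ bound gives, for $1\le a\le2$,
$$
\|U(t)P_Nf\|_{a'}\lesssim N^{2\sigma}(1+N^4|t|)^{-\sigma}\|P_Nf\|_a,\qquad \sigma=n\big(\tfrac1a-\tfrac12\big). \tag{2}
$$

**Lions' inequality** [Li]. Let $Q_x=x+[0,1]^n$. Summing the Sobolev inequality over these cubes gives
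$$
\|f\|_q^q=\sum_{x\in\mathbb Z^n}\|f\|_{L^q(Q_x)}^q\lesssim\|f\|_{H^2}^2\sup_{x\in\mathbb Z^n}\|f\|_{L^q(Q_x)}^{q-2}. \tag{3}
$$

Throughout, we give $\dot H^2$ the inner product and norm
$$
\langle f,g\rangle=\sum_NN^4(P_Nf,P_Ng),\qquad \|f\|=\langle f,f\rangle^{1/2}\simeq\|\Delta f\|_2 .
$$
Both $U(t)$ and $\tau_x$ are unitary for this inner product.

## 3. Almost orthogonality of increments

In this section $w$ is any global solution with $\sup_t\|w(t)\|_{H^2}\le E$. Put
$$z(t)=U(-t)w(t),\qquad A=\sup_t\|w(t)\|.$$
The first lemma is the double Duhamel argument, as used in [T2] and [R].

**Lemma 1.** *Let $a,\sigma$ be as in (2), with $\sigma>2$. For $t_0\le t_1\le t_2\le t_3$,*
$$
\big|\big(P_N[z(t_3)-z(t_2)],\,P_N[z(t_1)-z(t_0)]\big)\big|\le b_N(t_2-t_1), \tag{4}
$$
*where*
$$
b_N(d)=C_{n,\sigma}\,N^{2\sigma-8}(1+N^4d)^{2-\sigma}\sup_t\|P_NF(w(t))\|_a^2 .
$$

*Proof.* Since $z'(t)=-iU(-t)F(w(t))$, the left side of (4) is at most
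$$
\int_{t_2}^{t_3}\!\int_{t_0}^{t_1}\big|\big(P_NF(w(s)),\,U(s-s')P_NF(w(s'))\big)\big|\,ds'\,ds .
$$
Apply Hölder's inequality, (2), and
$$
\int_0^\infty\!\!\int_0^\infty\big(1+N^4(d+s+s')\big)^{-\sigma}ds\,ds'=\frac{N^{-8}(1+N^4d)^{2-\sigma}}{(\sigma-1)(\sigma-2)}.\qquad\square
$$

**Lemma 2.** *There are $\varepsilon,\theta>0$, depending only on $n,p$, such that the choice $\sigma=2+\varepsilon$ gives*
$$
N^4b_N(d)\lesssim A^{2+2\theta}\min(N,N^{-1})^{2\varepsilon}(1+N^4d)^{-\varepsilon}. \tag{5}
$$

*Proof.* The condition on $p$ says exactly that $2<\frac{n(p-1)}4<\frac{2n}{n-4}$. Choose $0<\varepsilon<\frac12$ so that both exponents $r_\pm=\frac{n(p-1)}{4\pm\varepsilon}$ lie in this open interval. Then $\frac1a=\frac12+\frac{2+\varepsilon}n<1$, because $n\ge5$.

Let $\|f\|_{H^2}\le E$. By Gagliardo–Nirenberg, $\|f\|_{r_\pm}^{p-1}\lesssim\|f\|^\theta$ for some $\theta>0$. The Hölder and Sobolev inequalities give
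$$
\|F(f)\|_a\le\|f\|_{r_+}^{p-1}\|f\|_{\frac{2n}{n-4}}\lesssim\|f\|^{1+\theta}.
$$
Since $|F(\alpha)-F(\beta)|\lesssim(|\alpha|+|\beta|)^{p-1}|\alpha-\beta|$, they also give
$$
\|\tau_hF(f)-F(f)\|_a\lesssim\|f\|_{r_-}^{p-1}\|\tau_hf-f\|_{\dot H^{2-2\varepsilon}}\lesssim|h|^{2\varepsilon}\|f\|^{1+\theta}.
$$
Here we used $\frac1a=\frac{4-\varepsilon}n+\big(\frac12-\frac{2-2\varepsilon}n\big)$ and $|e^{ih\cdot\xi}-1|\lesssim(|h||\xi|)^{2\varepsilon}$.

The kernel of $P_N$ is a Schwartz function of mean zero, rescaled to length $1/N$. Hence the last two displays imply
$$\|P_NF(f)\|_a\lesssim\min(1,N^{-2\varepsilon})\|f\|^{1+\theta}.$$
Insert this in the definition of $b_N$. $\square$

Summing (4) with weights $N^4$, we obtain
$$
|\langle z(t_3)-z(t_2),\,z(t_1)-z(t_0)\rangle|\lesssim A^{2+2\theta}\,\omega(t_2-t_1), \tag{6}
$$
where
$$\omega(d)=\sum_N\min(N,N^{-1})^{2\varepsilon}(1+N^4d)^{-\varepsilon}.$$
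The function $\omega$ is bounded, and $\omega(d)\to0$ as $d\to\infty$.

## 4. Radiation and time averages

Now take $w=u$.

**The radiation.** Let $f,g$ be weak $H^2$ limit points of $z(t)$ as $t\to\infty$. In (6), send $t_3,t_2,t_1,t_0$ to infinity in that order, along sequences giving the limits $f,g,f,g$. This yields $\|f-g\|^2=0$. So $z(t)$ has a weak limit $u_+$. Consequently $\|v(t)\|_{H^2}\le2E$, and
$$y(t):=U(-t)v(t)=z(t)-u_+\rightharpoonup0 .$$

Next take $t_0=0$ and $t_3\to\infty$ in (4). For $t,d\ge0$ we get
$$|(P_Ny(t+d),P_N[y(t)-y(0)])|\le b_N(d).$$
Let $0\le c_N\le1+N^4$. The functional $f\mapsto\sum_Nc_N(P_Nf,P_Ny(0))$ is bounded on $H^2$, so its value at $y(t+d)$ tends to zero. Therefore
$$
\limsup_{t\to\infty}\Big|\sum_Nc_N\big(P_Ny(t+d),P_Ny(t)\big)\Big|\le\sum_Nc_Nb_N(d). \tag{7}
$$
We use (7) three times.

**Condition (L) for $n\ge9$.** Take $a=\max(1,2/p)$. Then $\|F(u)\|_a=\|u\|_{\max(p,2)}^p\lesssim1$ and
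$$\sigma=\tfrac n2\min(1,p-1)>4.$$
With $d=0$ and $c_N=\mathbf 1_{N\le2/R}$, the right side of (7) is $O(R^{8-2\sigma})$. This proves (L), so (a) will follow from (c). *The assumption $n\ge9$ is used nowhere else.*

**Frequency tails in $\dot H^2$.** From now on $\sigma=2+\varepsilon$. Taking $d=0$ and $c_N=N^4\mathbf 1_{N\notin[1/R,R]}$, and using (5), we get
$$
\limsup_{t\to\infty}\sum_{N\notin[1/R,R]}N^4\|P_Nv(t)\|_2^2\lesssim R^{-2\varepsilon}. \tag{8}
$$

**Time averages.** Taking $c_N=N^4$ gives $\limsup_{t\to\infty}|\langle y(t+d),y(t)\rangle|\lesssim\omega(d)$. Define
$$
M_Tv(t)=\frac1T\int_0^TU(-s)v(t+s)\,ds=U(t)\,\frac1T\int_0^Ty(t+s)\,ds .
$$
Expand the square of the norm and apply Fatou's lemma to the bounded integrand. This gives
$$
\limsup_{t\to\infty}\|M_Tv(t)\|^2\lesssim\eta(T):=\frac1{T^2}\int_0^T\!\!\int_0^T\omega(|s-s'|)\,ds\,ds', \tag{9}
$$
and $\eta(T)\to0$ as $T\to\infty$. On the other hand, Duhamel's formula reads
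$$v(t)=U(-s)v(t+s)+i\int_0^sU(-s')F(u(t+s'))\,ds'.$$
Averaging over $s\in[0,T]$, we find
$$
v(t)=M_Tv(t)+i\int_0^T\Big(1-\frac sT\Big)U(-s)F(u(t+s))\,ds. \tag{10}
$$

These facts show that $v(t)$ is almost orthogonal to every function that is small in $L^q$.

**Lemma 3.** *For each $\kappa>0$ there is $C_\kappa=C(\kappa,n,p,E)$ such that, for all sufficiently large $t$,*
$$
|\langle v(t),g\rangle|\le\kappa\|g\|+C_\kappa\|g\|_q\qquad\text{for all }g\in H^2 .
$$

*Proof.* Choose $R$ and $T$ large in terms of $\kappa,n,p,E$, and then let $t$ be large. By (8) and Cauchy–Schwarz, the frequencies $N\notin[1/R,R]$ contribute at most $\frac\kappa2\|g\|$ to $\langle v(t),g\rangle$.

For the finitely many other frequencies, insert (10). By (9), the term $M_Tv(t)$ contributes at most $\frac\kappa2\|g\|$. The integral contributes at most
$$
\sum_{1/R\le N\le R}N^4\int_0^T\|F(u(t+s))\|_{q'}\,\|U(s)P_N^2g\|_q\,ds\le C_\kappa\|g\|_q .
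$$
The last step is Young's inequality: the kernels of $U(s)P_N^2$ are bounded in $L^1$ for these $N$ and $s$. $\square$

## 5. Nonzero weak limits are not small

**Lemma 4.** *There is $\delta=\delta(n,p,E)>0$ with the following property. If $t_k\to\infty$ and $\tau_{-x_k}v(t_k)\rightharpoonup\phi\ne0$ in $H^2$, then $\|\phi\|_{L^q(Q_x)}>\delta$ for some $x\in\mathbb Z^n$.*

*Proof.* **Step 1: a limit solution.** The solutions $u_k(t)=\tau_{-x_k}u(t_k+t)$ are bounded by $E$ in $H^2$. By (1), they are uniformly Lipschitz in time with values in $H^{-2}$. By Arzelà–Ascoli, along a subsequence, $u_k(t)\rightharpoonup w(t)$ in $H^2$ for every $t\in\mathbb R$.

By (2) and density, $\tau_{-x_k}U(t_k+t)u_+\rightharpoonup0$. So $w(t)$ is also the weak limit of $\tau_{-x_k}v(t_k+t)$, and $w(0)=\phi$. By weak lower semicontinuity, (8) and (9) give, for every $t\in\mathbb R$,
$$
\sum_{N>R}N^4\|P_Nw(t)\|_2^2\lesssim R^{-2\varepsilon},\qquad\|M_Tw(t)\|^2\lesssim\eta(T).
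$$
The first bound and continuity in $H^{-2}$ show that $w\in C(\mathbb R;H^2)$.

By Rellich's theorem, $u_k(t)\to w(t)$ in $L^q_{\rm loc}$, so $F(u_k(t))\rightharpoonup F(w(t))$ in $L^{q'}$. Duhamel's formula, tested against Schwartz functions, passes to the limit by dominated convergence. Thus $w$ is a global solution bounded by $E$ in $H^2$.

**Step 2: $w$ is not small at all times.** Let $\zeta(t)=U(-t)w(t)$ and $A=\sup_t\|w(t)\|>0$. By (6),
$$
|\langle\zeta(t_3)-\zeta(t),\,\zeta(t)-\zeta(t_0)\rangle|\lesssim A^{2+2\theta}\qquad(t_0\le t\le t_3).
$$
Average the inner product over $t_3\in[t,t+T]$ and $t_0\in[t-T,t]$. By Step 1, the mean of $\zeta$ over any interval of length $T$ has norm $O(\eta(T)^{1/2})$. Letting $T\to\infty$ gives $\|w(t)\|^2\lesssim A^{2+2\theta}$ for every $t$. Hence $A\gtrsim1$.

**Step 3: $w$ is not small at time zero.** For $\|f\|_{H^2}\le E$, Gagliardo–Nirenberg gives $\|f\|_q^q\lesssim\|\Delta f\|_2^{n(p-1)/4}$, and the exponent exceeds 2. So for a small $c=c(n,p,E)>0$,
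$$
\tfrac14\|\Delta f\|_2^2\le\mathcal E(f)\le\|\Delta f\|_2^2\qquad\text{whenever also }\|\Delta f\|_2\le c .
$$
By Step 2, we may choose $c$ so that $\sup_t\|\Delta w(t)\|_2>c$ as well. If $\|\Delta\phi\|_2<c/2$, continuity gives a time $t$ with $\|\Delta w(t)\|_2=c$. Then
$$c^2/4\le\mathcal E(w(t))=\mathcal E(\phi)<c^2/4,$$
which is impossible. Hence $\|\phi\|\gtrsim1$.

**Step 4: concentration.** Apply Lemma 3 at time $t_k$ with $g=\tau_{x_k}\phi$, and let $k\to\infty$. We get
$$\|\phi\|^2\le\kappa\|\phi\|+C_\kappa\|\phi\|_q.$$
For small $\kappa=\kappa(n,p,E)$, Step 3 now gives $\|\phi\|_q\gtrsim1$. Inequality (3) finishes the proof. $\square$

## 6. Proof of the Theorem

Let $X=\dot H^2$ for part (b). Let $X=H^2$ when (L) is assumed.

### The centres

Since $\|v(t)\|_q\lesssim1$, there is an integer $J=J(n,p,E)\ge1$ such that at most $J$ points $x\in\mathbb Z^n$ satisfy
$$\|v(t)\|_{L^q(Q_x)}>\delta.$$
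Choose $x_1(t),\dots,x_J(t)\in\mathbb Z^n$ to include all such points. Repetitions are allowed.

### Decomposition along a sequence of times

Let $t_k\to\infty$ and write $x_j^k=x_j(t_k)$. Pass to a subsequence along which:

- each difference $x_i^k-x_j^k$ is either constant or tends to infinity;
- $\tau_{-x_j^k}v(t_k)\rightharpoonup\phi_j$ in $H^2$ for each $j$.

Call $i$ and $j$ equivalent if $x_i^k-x_j^k$ is constant, and let $I$ contain one index from each class. Define $r_k$ by
$$
v(t_k)=\sum_{i\in I}\tau_{x_i^k}\phi_i+r_k . \tag{11}
$$
Then $r_k$ is bounded in $H^2$, and $\tau_{-x_j^k}r_k\rightharpoonup0$ for every $j$. We claim that $r_k\to0$ in $X$.

First, $\|r_k\|_q\to0$. Otherwise (3) and Rellich's theorem give $m_k\in\mathbb Z^n$ with $\tau_{-m_k}r_k\rightharpoonup\phi\neq0$ along a subsequence. Since $\tau_{-x_j^k}r_k\rightharpoonup0$, we must have $|m_k-x_j^k|\to\infty$ for every $j$. Hence also $\tau_{-m_k}v(t_k)\rightharpoonup\phi$. By Lemma 4 and Rellich's theorem, there is a fixed $x\in\mathbb Z^n$ with $\|v(t_k)\|_{L^q(Q_{x+m_k})}>\delta$ for large $k$. So $x+m_k$ is one of the centres $x_j^k$, a contradiction.

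Next,
$$
\|r_k\|^2=\langle v(t_k),r_k\rangle-\sum_{i\in I}\langle\phi_i,\tau_{-x_i^k}r_k\rangle .
$$
The first term tends to zero by Lemma 3, and the others by weak convergence. This proves the claim for $X=\dot H^2$.

Finally, let $\Pi_R$ be the Fourier projection onto $|\xi|\le1/R$. Then
$$
\|r_k\|_2\le\|\Pi_Rv(t_k)\|_2+\sum_{i\in I}\|\Pi_R\phi_i\|_2+R^2\|\Delta r_k\|_2 .
$$
If (L) holds, let $k\to\infty$ and then $R\to\infty$. This proves the claim for $X=H^2$.

### The compact set

For each $t$, define a partition of unity by
$$
\rho_j(x)=(1+|x-x_j(t)|^2)^{-1/2},\qquad\rho=\sum_{j=1}^J\rho_j,\qquad\chi_j=\rho_j/\rho .
$$
We have $|\nabla^l\chi_j|\lesssim_l\rho^l\le J^l$. The Hardy–Rellich inequalities, valid for $n\ge5$, give
$$\|\rho\nabla f\|_2+\|\rho^2f\|_2\lesssim\|\Delta f\|_2.$$
So multiplication by $\chi_j$ is bounded on $\dot H^2$ and on $H^2$, uniformly in the centres. Put
$$
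h_j(t)=\tau_{-x_j(t)}\big(\chi_j(t)v(t)\big),\qquad\text{so that}\qquad v(t)=\sum_{j=1}^J\tau_{x_j(t)}h_j(t). \tag{12}
$$

We show that *every sequence $h_j(t_k)$ with $t_k\to\infty$ has a subsequence converging in $X$.* By (11), along a subsequence,
$$
h_j(t_k)=\sum_{i\in I}\tau_{x_i^k-x_j^k}\big(\chi_{ij}^k\phi_i\big)+o_X(1),\qquad\chi_{ij}^k=\tau_{-x_i^k}\chi_j(t_k).
$$
By Arzelà–Ascoli we may assume that each $\chi_{ij}^k$ converges in $C^2_{\rm loc}$. Since $\chi_j\le\rho_j/\rho_i$, the limit is zero unless $i$ is equivalent to $j$. These multipliers are uniformly bounded on $X$, and $C_c^\infty$ is dense in $X$. Hence $\chi_{ij}^k\phi_i$ converges in $X$, with limit zero unless $i$ is equivalent to $j$. For that one index $i$, the translation $x_i^k-x_j^k$ is constant. Thus $h_j(t_k)$ converges in $X$.

Let $K$ be the set of all limits in $X$ of sequences $h_j(t_k)$, with $1\le j\le J$ and $t_k\to\infty$. It is bounded in $H^2$, and the property just proved gives $\operatorname{dist}_X(h_j(t),K)\to0$.

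The set $K$ is also compact in $X$. Indeed, given $f_k\in K$, choose $j_k$ and $t_k\ge k$ with $\|f_k-h_{j_k}(t_k)\|_X\le1/k$. Along a subsequence, $j_k$ is constant and $h_{j_k}(t_k)$ converges to a point of $K$. So does $f_k$.

By (12), $\operatorname{dist}_X(v(t),K_J)\to0$. This proves (b) and the sufficiency of (L) in (c).

Conversely, if $K$ is compact in $H^2$, then
$$\sup_{f\in K_J}\|\Pi_Rf\|_2\le J\sup_{h\in K}\|\Pi_Rh\|_2\to0\qquad(R\to\infty).$$
So the conclusion of (a), with any $J$, implies (L). This completes (c). Since (L) was proved for $n\ge9$ in Section 4, part (a) follows. $\blacksquare$

## 7. The low-frequency condition when $5\le n\le8$

Nothing above depends on this section. It explains why (L) cannot be taken from [R]. All comments refer to the arXiv text.

For $5\le n\le8$ we have $p>2$, and Section 7 of [R] estimates $F(u)$ in $L^1$. In our notation, it bounds the main term of the low-frequency mass by
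$$
\sum_{N\le1/R}\ \int_t^\infty\!\!\int_0^t\min\big(N^n,\ N^{-n}|t'-t''|^{-n/2}\big)\,dt''\,dt',
$$
and asserts that this is at most a constant times a negative power of $R$.

However, if $t\ge N^{-4}$, the region $t'-t''\le N^{-4}$ alone contributes $\frac12N^{n-8}$ to the term with index $N$. For $n\le8$ the sum therefore tends to infinity with $t$, for every fixed $R$. The step is valid only for $n\ge9$.

A sharper linear estimate cannot repair it. Take a nonzero Schwartz function $g$ and set
$$
W(t,x)=t^{-n/8}g(t^{-1/4}x),\qquad t\ge1 .
$$
Then $W$ is bounded in $H^2$, has constant mass, and satisfies $U(-t)W(t)\rightharpoonup0$. Moreover
$$
(i\partial_t+\Delta^2)W=t^{-1-n/8}\,\tilde g(t^{-1/4}x)
$$
for a Schwartz function $\tilde g$. When $n\le8$, this forcing term and each of its spatial derivatives are bounded in every $L^a$, $1\le a\le\infty$, uniformly in $t$. Yet all the mass of $W$ moves to frequency zero, so $W$ violates (L).

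Thus, for $n\le8$, condition (L) does not follow from Duhamel's formula, mass conservation and uniform Sobolev bounds on the solution and the forcing term. The function $W$ does not solve (1), so it is not a counterexample to Roy's statement. I do not know whether every bounded solution of (1) satisfies (L) when $5\le n\le8$.
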